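\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}
\newcommand{\bfa}{\mathbf a}\newcommand{\bfj}{\mathbf j}
\newcommand{\bfk}{\mathbf k}\newcommand{\bfn}{\mathbf n}
\newcommand{\bfq}{\mathbf q}\newcommand{\bfH}{\mathbf H}
\newcommand{\bfalp}{\boldsymbol\alpha}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Quadratic sequences in higher dimensions]{Pair correlation of quadratic sequences\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the sequence $n^2\bfalp$ has Poissonian pair correlation on a torus of any dimension, under a Diophantine condition whose exponent is best possible. We also confirm the Berry--Tabor conjecture for the pair correlation of Diophantine boxed oscillators with any number of degrees of freedom. Both results rest on a mean value theorem for lattices defined by a single linear congruence.
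\end{abstract}
\maketitle

\section{Introduction}
Given $\bfalp\in\R^r$ and a bounded Jordan measurable set $\mathcal B\subset\R^r$, we study the counting function
$$\mathcal R_N(\mathcal B)=N^{-1}\#\{1\le m\ne n\le N:\ (m^2-n^2)\bfalp\in N^{-1/r}\mathcal B+\Z^r\}.$$
The sequence $n^2\bfalp$ has \emph{Poissonian pair correlation} when $\mathcal R_N(\mathcal B)\to\operatorname{vol}\mathcal B$ for every $\mathcal B$, as happens almost surely for independent random points of $\R^r/\Z^r$. For $r=1$, Rudnick and Sarnak \cite{RS} proved this for almost all $\alpha$, and conjectured it for every Diophantine $\alpha$. Marklof and Str\"ombergsson \cite{MS} and Heath-Brown \cite{HB} gave other approaches to the metric theorem, and the conjecture has just been proved by Hille \cite{Hi}. For $r\ge2$, the metric theorem is due to Hinrichs, Kaltenb\"ock, Larcher, Stockinger and Ullrich \cite{HKLSU}, but as far as we know no specific vector $\bfalp$ has been handled. We determine the critical Diophantine exponent in every dimension.

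\begin{theorem}\label{t1}
Suppose that, for some $w<2r$, one has $\|\bfq\cdot\bfalp\|\gg|\bfq|^{-w}$ for all non-zero $\bfq\in\Z^r$. Then $n^2\bfalp$ has Poissonian pair correlation. This conclusion fails whenever $\inf_{\bfq\ne0}|\bfq|^{2r}\|\bfq\cdot\bfalp\|=0$.
\end{theorem}

The case $r=1$ is Hille's theorem. When $1,\alpha_1,\dots,\alpha_r$ are algebraic and linearly independent over $\Q$, Schmidt's theorem \cite{Sc} permits any $w>r$. Thus Theorem \ref{t1} applies, for instance, to $(\sqrt2n^2,\sqrt3n^2)$.

Interest in such questions stems from the conjecture of Berry and Tabor \cite{BT} that the energy levels of a generic integrable system have Poissonian local statistics. Let $s,t\ge1$, put $d=s+t$, and consider a particle confined by parallel walls in $s$ directions and by a harmonic potential in the remaining $t$. The levels of this \emph{boxed oscillator} are
$$E(\bfn)=\sum_{i\le s}\theta_in_i^2+\sum_{s<i\le d}\theta_i(n_i-\tfrac12)\qquad(\bfn\in\N^d),$$
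where the $\theta_i$ are positive. The number of levels up to $T$ is asymptotic to $c_\theta T^\kappa$, where $\kappa=s/2+t$ and $c_\theta>0$. Hence the numbers $\xi(\bfn)=c_\theta E(\bfn)^\kappa$ have mean spacing $1$.

\begin{theorem}\label{t2}
Suppose that for each $\eps>0$ and $1\le j\le d$, one has
\begin{equation}\label{dio}
|\theta\cdot z|\gg|z|^{1-j-\eps}
\end{equation}
for all $z\in\Z^d$ having exactly $j$ non-zero coordinates. Then for every bounded interval $I$, one has
$$\lim_{X\to\infty}X^{-1}\#\{(\bfn,\bfn'):\ \bfn\ne\bfn',\ \xi(\bfn)\le X,\ \xi(\bfn)-\xi(\bfn')\in I\}=|I|.$$
\end{theorem}

By \cite{Sc} again, the hypothesis holds whenever the $\theta_i$ are algebraic and linearly independent over $\Q$. The planar case $s=t=1$ is in essence the problem solved in \cite{Hi}, and we know of no earlier result for a specific boxed oscillator with $d\ge3$. For comparison, boxes without an oscillator were treated for $d=2$ by Eskin, Margulis and Mozes \cite{EMM}, and for $d=3$ by Kim, Marklof and Welsh \cite{KMW}, in both cases by means of Ratner's theorem.

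We deduce both theorems from a mean value estimate for lattices, and this requires some notation. Let $d\ge2$ and $0<\eta<1/2$. Let $\Lambda\subset\R^d$ be a lattice of determinant $1/H$, where $H$ is large, and let $\ell:\Lambda\to\Z$ be a surjective homomorphism. Write $\lambda_1\le\dots\le\lambda_d$ for the successive minima of a lattice. We call $(\Lambda,\ell)$ \emph{$\eta$-admissible} when
\begin{itemize}
\item[(A)] $\lambda_d(\Lambda)\le H^{-\eta}$, and
\item[(B)] $1\le|\ell(x)|\le H^{1/\eta}$ for all $x\in\Lambda$ with $0<|x|\le H^\eta$.
\end{itemize}
The lattice $\Lambda_h=\{x\in\Lambda:h\mid\ell(x)\}$ has determinant $h/H$. Finally, for any lattice $\Gamma\subset\R^d$, put
$$D(f;\Gamma)=\sum_{x\in\Gamma\setminus\{0\}}f(x)-\frac1{\det\Gamma}\int_{\R^d}f(x)\,dx.$$

\begin{theorem}\label{t3}
Let $f:\R^d\to\R$ be a Lipschitz function of compact support, and let $\varphi\in C_c^2(0,\infty)$. Then for every $\eta$-admissible pair, one has
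$$\sum_{h\ge1}\varphi(h/H)D(f;\Lambda_h)\ll H(\log H)^{-1/(21d)}.$$
The implicit constant depends only on $d$, $\eta$, $f$, a compact interval supporting $\varphi$, and a bound for the $C^2$-norm of $\varphi$.
\end{theorem}

Thus Siegel's mean value formula holds asymptotically along a family containing just one lattice for each modulus. A typical member of this family has only $O(1)$ points in the support of $f$, so the cancellation has to come from the sum over $h$.

To find it, we factorise $h=gpq$ with $p$ and $q$ small primes. The sublattice $\Lambda_{gp}$ of $\Lambda_g$ is specified by an integer vector modulo $p$, and two such vectors are proportional modulo few primes, as one sees from their $2\times2$ minors. The passage to lattices goes back to \cite{MS}, and Hecke averages and a determinant estimate are also the ingredients of Hille's work in the plane. There the number of sublattices of index $p$ is $p+1$. For $d\ge3$ it is about $p^{d-1}$, and the minors fall far short of showing that ours are evenly spread. We get round this by an entropy argument, which allows us to replace the congruence modulo $p$ by one belonging to another value of $g$. The large sieve then needs only the weak information that the minors supply.

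In what follows, statements involving $\eps$ are made for all $\eps>0$, and $\eps$ may change between occurrences. Implicit constants may depend on $\eps$ and on the data fixed in the theorems. We write $L=\log H$ and $e(y)=e^{2\pi iy}$, and $n\sim U$ means $U<n\le2U$. The Euclidean norm is $|x|$, and for real $y$ the distance to $\Z$ is $\|y\|$. The letters $p$ and $q$ denote primes.

\section{Auxiliary estimates}
We use the following facts from the geometry of numbers (see \cite[Chapter VIII]{Ca}). A lattice $\Gamma\subset\R^d$ satisfies $\lambda_1\cdots\lambda_d\asymp\det\Gamma$, and its dual satisfies $\lambda_1(\Gamma^*)\lambda_d(\Gamma)\asymp1$. It has a basis $b_1,\dots,b_d$, which we call \emph{reduced}, such that $|\sum k_ib_i|\asymp\max|k_i|\lambda_i$. Hence the number $Z(\rho;\Gamma)$ of non-zero points of $\Gamma$ of length at most $\rho$ satisfies
\begin{equation}\label{count}
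1+Z(\rho;\Gamma)\asymp\prod_{i\le d}\max\{1,\rho/\lambda_i\}.
\end{equation}
Moreover, when $T_1,\dots,T_n\ge T\ge1$, a sublattice of $\Z^n$ of index $m$ has
\begin{equation}\label{box}
O\bigl(T_1\cdots T_n(m^{-1}+T^{-1})\bigr)
\end{equation}
points in the box $|k_i|\le T_i$. Indeed, if these points span $\R^n$, then we rescale the box to a cube and apply (\ref{count}). Otherwise one of their coordinates is determined by the others.

Write $\|f\|_{\rm Lip}$ for the sum of $\sup|f|$ and the Lipschitz constant of $f$.

\begin{lemma}\label{l1}
If $f$ is supported in $|x|\le R$ and $0<\rho\le1$, then for every lattice $\Gamma\subset\R^d$ one has
$$D(f;\Gamma)\ll_R\|f\|_{\rm Lip}\,\rho^{1-d}(1+Z(\rho;\Gamma)).$$
\end{lemma}

\begin{proof}
Suppose that $\|f\|_{\rm Lip}=1$, and put $\Pi=\prod_{i<d}\max\{1,1/\lambda_i\}$. If $\lambda_d\le1$, we compare each $f(x)$ with the mean of $f$ over the translate by $x$ of a reduced fundamental parallelepiped. This gives $D(f;\Gamma)\ll1+\lambda_d/\det\Gamma\ll\Pi$. If $\lambda_d>1$, both terms in the definition of $D(f;\Gamma)$ are $O(\Pi)$. Since $\max\{1,1/\lambda\}\le\rho^{-1}\max\{1,\rho/\lambda\}$, the lemma follows from (\ref{count}).
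\end{proof}

We control short vectors by means of Hooley's function $\Delta(n)$, the largest number of divisors of $n$ in an interval $(e^u,e^{u+1}]$. One has $\Delta(mn)\le\tau(m)\Delta(n)$, where $\tau$ is the divisor function, and $\sum_{n\le T}\Delta(n)\ll T(\log T)^\eps$ (see \cite[Chapters 6 and 7]{HT}). Let $a\ne0$ and $b$ be coprime integers with $|a|,|b|\le T^A$, where $A$ is fixed and $T$ is large. The theorem of Nair and Tenenbaum \cite[Theorem 1]{NT} (see also \cite[Theorem 1]{He}), applied to a linear polynomial, shows that for $T^{1/2}\le U\le T$ one has
$$\sum_{k\sim U}\Delta(|ak+b|)\ll_A U\prod_{p\le U,\ p\nmid a}\Bigl(1-\frac1p\Bigr)\sum_{n\le U}\frac{\Delta(n)}n.$$
Here we put $\Delta(0)=0$. The primes dividing $a$ affect the product by a factor $O(\log\log T)$. On summing over dyadic intervals, and using the divisor bound when $|k|\le T^{1/2}$, we obtain
\begin{equation}\label{NT}
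\sum_{|k|\le T}\Delta(|ak+b|)\ll_A T(\log T)^\eps.
\end{equation}

\begin{lemma}\label{l2}
Let $(\Lambda,\ell)$ be $\eta$-admissible, and let $H^{-\eta/2}\le\rho\le1$. Then, uniformly in $U>0$, one has
$$\sum_{h\sim U}Z(\rho;\Lambda_h)\ll\rho^dHL^\eps.$$
\end{lemma}

\begin{proof}
By (B), the sum is at most $\sum\Delta(|\ell(x)|)$, taken over $x\in\Lambda$ with $|x|\le\rho$. Choose a reduced basis of $\Lambda$, and put $a_i=\ell(b_i)$. Then $\gcd(a_1,\dots,a_d)=1$ and $1\le|a_i|\le H^{1/\eta}$. The coordinates of $x$ lie in a box $|k_i|\le T_i$ with $T_1\cdots T_d\asymp\rho^dH$, and by (A) we may suppose that $T_i\ge H^{\eta/2}$.

Put $b=a_2k_2+\dots+a_dk_d$. By (\ref{NT}), the sum over $k_1$ is $O(\tau(\gcd(a_1,b))T_1L^\eps)$. When $m\mid a_1$, the condition $m\mid b$ defines a sublattice of $\Z^{d-1}$ of index $m$. Hence (\ref{box}) gives
$$\sum_{k_2,\dots,k_d}\tau(\gcd(a_1,b))\ll T_2\cdots T_d\sum_{m\mid a_1}(m^{-1}+H^{-\eta/2})\ll T_2\cdots T_dL^\eps,$$
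and the lemma follows.
\end{proof}

Our last tool is a form of the pinning lemma of Montanari \cite{Mo} and of Raghavendra and Tan \cite{RT}. Its application to residues modulo primes is in the spirit of Tao's entropy decrement argument \cite{Ta}. We use $\E$ for expectations and uniform averages.

\begin{lemma}\label{l3}
Let $\mathcal P$ be a finite set, and let $Y$ and $V_p$ $(p\in\mathcal P)$ be random variables on a finite probability space, with $Y$ taking at most $A$ values. Given $J\in\N$, there exist $0\le j<J$ and $p_1,\dots,p_j\in\mathcal P$ with the following property. Put $S=(V_{p_1},\dots,V_{p_j})$, and let $V_p'$ be the value of $V_p$ at a second sample point, drawn independently from the conditional distribution given $S$. Then for all functions $F_p$ with $|F_p|\le1$, one has
$$\E_{p\in\mathcal P}\bigl|\E F_p(Y,V_p)-\E F_p(Y,V_p')\bigr|\le(2J^{-1}\log A)^{1/2}.$$
\end{lemma}

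\begin{proof}
For any $p_1,\dots,p_J$, the chain rule for mutual information gives
$$\sum_{0\le j<J}{\rm I}(Y;V_{p_{j+1}}\mid V_{p_1},\dots,V_{p_j})={\rm I}(Y;V_{p_1},\dots,V_{p_J})\le\log A.$$
By averaging over $\mathcal P^J$, we find $j$ and $p_1,\dots,p_j$ with $\E_p\,{\rm I}(Y;V_p\mid S)\le J^{-1}\log A$. Now ${\rm I}(Y;V_p\mid S)$ is the relative entropy of the law of $(S,Y,V_p)$ with respect to that of $(S,Y,V_p')$. By Pinsker's inequality, the $\ell^1$-distance between these laws is at most $(2\,{\rm I}(Y;V_p\mid S))^{1/2}$. An application of Cauchy's inequality finishes the proof.
\end{proof}

\section{The mean value theorem}
In this section we prove Theorem \ref{t3}. Suppose that $f$ is supported in $|x|\le R$, where $R\ge2$, and put $\delta=L^{-1/(20d)}$. By Lemma \ref{l1}, there is a number
$$M\asymp\delta^{1-d}=\delta L^{1/20}$$
such that $|D(f;\Gamma)|\le M(1+Z(\delta;\Gamma))$ for every $\Gamma$. Let $D^*(\Gamma)$ be the point of $[-M,M]$ nearest to $D(f;\Gamma)$. Then
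\begin{equation}\label{trunc}
|D(f;\Gamma)-D^*(\Gamma)|\le MZ(\delta;\Gamma).
\end{equation}
The main work lies in a trilinear estimate for $D^*$.

\begin{lemma}\label{l4}
Suppose that
$$L^{1/20}\le\log P\le L^{1/10},\qquad L^{1/5}\le\log Q\le L^{1/4},\qquad GPQ\asymp H.$$
Then for all complex numbers $u_g$, $v_p$, $w_q$ of modulus at most $1$, one has
$$\sum_{g\sim G}\sum_{p\sim P}\sum_{q\sim Q}u_gv_pw_qD^*(\Lambda_{gpq})\ll\frac{\delta H}{\log P\log Q}.$$
\end{lemma}

\begin{proof}
We must show that the mean value of the summand is $O(\delta)$.

\emph{Step 1: coordinates.} Put $\sigma=(PQ)^{-1/d}L^{-1}$, and let $\mathcal G$ be the set of $g\sim G$ with $\lambda_1(\Lambda_g)>\sigma$. By Lemma \ref{l2}, only $O(G/L)$ integers $g\sim G$ lie outside $\mathcal G$. They contribute $O(M/L)=O(\delta)$ to the mean, and we discard them.

For $g\in\mathcal G$ one has $\lambda_d(\Lambda_g)\ll(PQ)^{-1/d}L^{d-1}$. Fix a reduced basis $b_1(g),\dots,b_d(g)$ of $\Lambda_g$, so that $|b_i(g)|\le1$, and let $B_g$ be the matrix with these columns. Define $\bfa_g\in\Z^d$ by
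$$\ell(B_g\bfk)=g\,\bfa_g\cdot\bfk\qquad(\bfk\in\Z^d).$$
This vector is primitive, because $\ell(\Lambda_g)=g\Z$. For a suitable $K\asymp1/\sigma$, each non-zero point of $\Lambda_g$ of length at most $R$ has the form $B_g\bfk$, with $\bfk$ in the set
$$\mathcal K=\{\bfk\in\Z^d:0<\max|k_i|\le K\}.$$
Note that $K^d\asymp L^dPQ$, whence $K\ge4P^2$ and $K^{d+1}\le Q^2$. Since $dK\le H^\eta$, condition (B) gives
\begin{equation}\label{nonzero}
1\le|\bfa_g\cdot\bfk|\le H^{1/\eta}\qquad(g\in\mathcal G,\ \bfk\in\mathcal K).
\end{equation}

We claim that for each $\bfa\in\Z^d$,
\begin{equation}\label{mult}
\#\{g\in\mathcal G:\bfa_g=\bfa\}\ll H^{1-\eta}.
\end{equation}
If $\bfa_g=\bfa$, then $a_2b_1(g)-a_1b_2(g)$ is a non-zero vector in the kernel of $\ell$. By (B), therefore, we may fix $i\in\{1,2\}$ with $|a_i|>H^\eta/2$. Now $g=\ell(b_i(g))/a_i$ is determined by $b_i(g)$, which is a point of $\Lambda_{|a_i|}$ in the unit ball. By (A) and (\ref{box}), applied in a reduced basis of $\Lambda$, there are $O(H^{1-\eta})$ such points. This proves (\ref{mult}).

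\emph{Step 2: replacing the congruence modulo $p$.} Choose $g\in\mathcal G$, $p\sim P$ and $q\sim Q$ independently and uniformly at random. For non-zero $\bfa\in\F_p^d$, put
$$\Gamma(\bfa)=\{B_g\bfk:\ \bfk\in\Z^d,\ q\mid\bfa_g\cdot\bfk,\ p\mid\bfa\cdot\bfk\}.$$
This lattice has determinant $gpq/H$, and $\Gamma(\bfa_g)=\Lambda_{gpq}$. Also
\begin{equation}\label{expl}
D(f;\Gamma(\bfa))=\sum_{\bfk\in\mathcal K}f(B_g\bfk)\one_{q\mid\bfa_g\cdot\bfk}\one_{p\mid\bfa\cdot\bfk}-\frac H{gpq}\int f.
\end{equation}
Let $Y$ record the prime $q$, the residue of $\bfa_g$ modulo $q$, and the nearest multiples of $Q^{-4}$ to $H/g$, to the entries of $B_g$, and to the real and imaginary parts of $u_g$. Then $Y$ takes $Q^{O(1)}$ values. When $p$ and $\bfa$ are given, $Y$ determines (\ref{expl}) to within $O(K^{d+1}Q^{-4})$. Hence there are functions $F_p$, bounded by $M$, with
$$u_gv_pw_qD^*(\Gamma(\bfa))=F_p(Y,\bfa)+O(Q^{-1}).$$

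Apply Lemma \ref{l3} on the space of pairs $(g,q)$, with $V_p=\bfa_g\bmod p$ and $J=\lfloor L^{3/4}\rfloor$. The variable $S$ depends only on $g$, and its level sets divide $\mathcal G$ into at most $(2P)^{dJ}\le H^{\eta/4}$ cells. Choose $g'$ uniformly from the cell containing $g$, and put $\Gamma'=\Gamma(\bfa_{g'})$. Since $M(J^{-1}\log Q)^{1/2}\ll ML^{-1/4}\ll\delta$, we obtain
\begin{equation}\label{swap}
\E\,u_gv_pw_qD^*(\Lambda_{gpq})=\E\,u_gv_pw_qD^*(\Gamma')+O(\delta).
\end{equation}

\emph{Step 3: the mean value over $\Gamma'$.} Let $f_1$ be supported in $|x|\le R$, with $\|f_1\|_{\rm Lip}\ll L$. Keeping the cells fixed, we show that for any coefficients of modulus at most $1$,
\begin{equation}\label{model}
\E\,u_gv_pw_qD(f_1;\Gamma')\ll L^{-1}.
\end{equation}
We start from the identity
\begin{equation}\label{split}
D(f_1;\Gamma')=\frac{D(f_1;\Lambda_{gq})}p+\sum_{\bfk\in\mathcal K}f_1(B_g\bfk)\one_{q\mid\bfa_g\cdot\bfk}\Bigl(\one_{p\mid\bfa_{g'}\cdot\bfk}-\frac1p\Bigr).
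\end{equation}
An integer has $O(L)$ representations as $gq$, so Lemma \ref{l2} gives $\E Z(P^{-1/d};\Lambda_{gq})\ll L^2$. By Lemma \ref{l1}, the first term on the right of (\ref{split}) therefore contributes $O(L^3P^{-1/d})$ to (\ref{model}).

Conditionally on the cell $\mathcal C$ containing $g$, the pairs $(g,q)$ and $(g',p)$ are independent. By (\ref{nonzero}), for fixed $g$ and $\bfk$ the probability that $q\mid\bfa_g\cdot\bfk$ is $O(L^2/Q)$. The second term in (\ref{split}) thus contributes
\begin{equation}\label{second}
\ll\frac{L^2}Q\sum_{\mathcal C}\frac{|\mathcal C|}{|\mathcal G|}\sum_{\bfk\in\mathcal K}|\Omega_{\mathcal C}(\bfk)|,
\end{equation}
where
$$\Omega_{\mathcal C}(\bfk)=\E_{g'\in\mathcal C}\,\E_{p\sim P}\,v_p\bigl(\one_{p\mid\bfa_{g'}\cdot\bfk}-1/p\bigr).$$
Let $n_P$ be the number of primes $p\sim P$. For non-zero $\bfa\in\F_p^d$, let $\mu_p(\bfa)$ be the proportion of $g'\in\mathcal C$ for which $\bfa_{g'}$ is proportional to $\bfa$ modulo $p$. Detecting divisibility with additive characters, we have
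$$\Omega_{\mathcal C}(\bfk)=\frac1{n_P}\sum_{p\sim P}\frac{v_p}p\sum_{\bfa\in\F_p^d\setminus\{0\}}\mu_p(\bfa)e(\bfa\cdot\bfk/p).$$
Any two of the frequencies $\bfa/p$ differ modulo $1$, in some coordinate, by at least $(2P)^{-2}\ge1/K$. The $d$-dimensional large sieve \cite{Hu} therefore yields
$$\sum_{\bfk\in\mathcal K}|\Omega_{\mathcal C}(\bfk)|^2\ll\frac{K^d}{n_P^2P^2}\sum_{p\sim P}\sum_{\bfa}\mu_p(\bfa)^2.$$
The inner sum is $p-1$ times the proportion of pairs $g_1,g_2\in\mathcal C$ with $\bfa_{g_1}$ and $\bfa_{g_2}$ proportional modulo $p$. If $\bfa_{g_1}\ne\pm\bfa_{g_2}$, then these primitive vectors have a non-zero $2\times2$ minor of size $O(H^{2/\eta})$, and so they are proportional modulo only $O(L)$ primes. We count the remaining pairs by (\ref{mult}), and obtain
$$\sum_{\bfk\in\mathcal K}|\Omega_{\mathcal C}(\bfk)|^2\ll\frac{K^d}{n_P^2P}\Bigl(L+\frac{PH^{1-\eta}}{|\mathcal C|}\Bigr).$$
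There are at most $H^{\eta/4}$ cells, and $|\mathcal G|\gg H^{1-\eps}$. Hence the average of this expression with weights $|\mathcal C|/|\mathcal G|$ is $O(K^dL^2P^{-3})$. By Cauchy's inequality, (\ref{second}) is
$$\ll L^3K^dQ^{-1}P^{-3/2}\ll L^{d+3}P^{-1/2}.$$
Since $P$ exceeds every fixed power of $L$, this proves (\ref{model}).

\emph{Step 4: the truncation.} Apply (\ref{model}) with all coefficients equal to $1$, and with $f_1$ lying between the indicator functions of the balls of radii $\delta$ and $2\delta$. This shows that $\E Z(\delta;\Gamma')\ll\delta^d$. By (\ref{trunc}), together with (\ref{model}) for $f$ itself, it follows that
$$\E\,u_gv_pw_qD^*(\Gamma')\ll L^{-1}+M\delta^d\ll\delta.$$
In view of (\ref{swap}), the lemma is proved.
\end{proof}

We factorise the moduli by means of Ramar\'e's identity, in the manner of Matom\"aki and Radziwi{\l}{\l} \cite{MR}.

\begin{proof}[The proof of Theorem \ref{t3}]
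Let $\mathcal P_1$ and $\mathcal P_2$ be the sets of primes whose logarithms lie in $(L^{1/20},L^{1/10}]$ and $(L^{1/5},L^{1/4}]$ respectively. Let $\omega_i(g)$ be the number of primes of $\mathcal P_i$ dividing $g$, and put
$$W(h)=\sum_{\substack{gpq=h\\ p\in\mathcal P_1,\ q\in\mathcal P_2}}\frac1{(1+\omega_1(g))(1+\omega_2(g))}.$$
Since $1+\omega_i(g)\ge\omega_i(h)$, we have $0\le W(h)\le1$. Moreover $W(h)=1$ unless $\omega_1(h)\omega_2(h)=0$, or $h$ is divisible by the square of a prime in $\mathcal P_1\cup\mathcal P_2$. By an upper bound sieve, there are $O(HL^{-1/20})$ such exceptions with $h\ll H$. Thus (\ref{trunc}) and Lemma \ref{l2} give
$$\sum_h\varphi(h/H)D(f;\Lambda_h)=\sum_h\varphi(h/H)W(h)D^*(\Lambda_h)+O(\delta HL^\eps).$$
Insert the definition of $W$, and split $g$, $p$ and $q$ into dyadic ranges. For each $P$ and $Q$, only $O(1)$ values of $G$ occur, and they satisfy $GPQ\asymp H$. We separate the variables by writing $\varphi(y)=\int_\R\psi(\beta)y^{i\beta}\,d\beta$, where $\int|\psi|\ll1$. Lemma \ref{l4} then bounds the sum on the right by
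$$\ll\delta H\sum_{P,Q}\frac1{\log P\log Q}\ll\delta H(\log L)^2.$$
Since $\delta=L^{-1/(20d)}$, the theorem follows.
\end{proof}

\section{Squares on a torus}
Let $(\Lambda,\ell)$ be $\eta$-admissible, and fix $c\in\N$. For large $H$, the pair $(\Lambda_c,\ell/c)$ is $\eta/2$-admissible. Theorem \ref{t3} therefore shows that
\begin{equation}\label{asym}
\sum_{k\ge1}\varphi(k/H)\sum_{x\in\Lambda_{ck}\setminus\{0\}}f(x)=\frac Hc\int f\int_0^\infty\varphi(u)\frac{du}u+o(H),
\end{equation}
with the uniformity stated there.

The map $(m,n)\mapsto(k,z)=(m+n,m^2-n^2)$ is a bijection from the pairs of integers with $m+n>0$ to the pairs with $k>0$ and $z\equiv k^2\pmod{2k}$. This congruence is detected by the identity
\begin{equation}\label{parity}
\one_{z\equiv k^2\,({\rm mod}\ 2k)}=\one_{k\mid z}-\one_{2k\mid z}+\one_{2\mid k}\,(2\cdot\one_{2k\mid z}-\one_{k\mid z}).
\end{equation}

\begin{lemma}\label{l5}
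Place a mass $1/H$ at $(x,k/H)$ for each non-zero $x\in\Lambda$ and each $k\in\N$ with $\ell(x)\equiv k^2\pmod{2k}$. Along any sequence of $\eta$-admissible pairs with $H\to\infty$, these measures converge vaguely on $\R^d\times(0,\infty)$ to $dx\,du/(2u)$.
\end{lemma}

\begin{proof}
The measures are positive, so it suffices to test them against products $f(x)\varphi(u)$ of smooth functions of compact support. Apply (\ref{asym}) to each term of (\ref{parity}), replacing $k$ by $2k$ in the last two. The coefficient of the main term is $1-\frac12+\frac12-\frac12=\frac12$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
Take $d=r+1$ and $H=N$. Let $\Lambda$ consist of the points
$$x=(x_0,x')=\bigl(z/N^2,\ N^{1/r}(z\bfalp-\bfj)\bigr)\qquad(z\in\Z,\ \bfj\in\Z^r),$$
and put $\ell(x)=z$. Then $\det\Lambda=1/N$. A non-zero point with $z=0$ has length at least $N^{1/r}$, so (B) holds for small $\eta$. The dual lattice consists of the points $(N^2(j_0-\bfq\cdot\bfalp),N^{-1/r}\bfq)$ with $j_0\in\Z$ and $\bfq\in\Z^r$. A non-zero dual point of length at most $N^{2\eta}$ would satisfy
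$$0<|\bfq|\le N^{1/r+2\eta}\quad\text{and}\quad\|\bfq\cdot\bfalp\|\le N^{2\eta-2}.$$
Since $w<2r$, this is impossible when $\eta$ is small and $N$ is large. Hence $\lambda_d(\Lambda)\ll N^{-2\eta}$, and (A) holds.

Put $u=(m+n)/N$ and $z=m^2-n^2$. The conditions $0<m,n\le N$ become $|x_0|<u^2$ and $|x_0|\le u(2-u)$. When $x'\in\mathcal B$ and $N$ is large, the condition $m\ne n$ is equivalent to $x\ne0$. Fix $\gamma\in(0,1)$. By Lemma \ref{l5}, the contribution to $\mathcal R_N(\mathcal B)$ of the pairs with $u>\gamma$ tends to
$$\operatorname{vol}\mathcal B\int_\gamma^2\min\{u,2-u\}\,du=(1-\gamma^2/2)\operatorname{vol}\mathcal B.$$
If $m+n\sim U$ with $1\le U\le N$, then for a pair that is counted, $(m^2-n^2)\bfalp$ lies within $O(U^{-1/r})$ of $\Z^r$. Lemma \ref{l5}, with $U$ in place of $N$, shows that there are $O(U)$ such pairs. Hence the pairs with $u\le\gamma$ contribute $O(\gamma)$, and the first assertion follows on letting $\gamma\to0$.

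For the second, let $C\ge4$, and choose $\bfq\ne0$ with $\|\bfq\cdot\bfalp\|\le(4C)^{-1}(C|\bfq|)^{-2r}$. Put $N=\lceil(C|\bfq|)^r\rceil$. The balls of radius $N^{-1/r}$ about the points $n^2\bfalp$ with $n\le N$ all lie in $\{y\in\R^r/\Z^r:\|\bfq\cdot y\|\le2/C\}$, a set of measure $4/C$. Let $v$ be the volume of the unit ball, and let $\mathcal B$ be the ball of radius $2$. The sum of the indicator functions of our $N$ balls has integral $v$, and its square has integral at most $v(1+\mathcal R_N(\mathcal B))$. Cauchy's inequality gives $1+\mathcal R_N(\mathcal B)\ge Cv/4$, so $\mathcal R_N(\mathcal B)$ is unbounded.
\end{proof}

\section{Boxed oscillators}
We now assume (\ref{dio}). Scaling $\theta$ does not alter $\xi(\bfn)$, so we may suppose that $\theta_d=1$. Put $\nu=1/(2d^2)$, let $N$ be large, and let $\bfH=(H_1,\dots,H_s)$ satisfy $N^{1-\nu}\le H_i\le N$. For $z\in\Z^d$, define $x=x(z)\in\R^d$ by
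$$x_i=\frac{z_i}{NH_i}\quad(i\le s),\qquad x_i=\frac{z_i}{N^2}\quad(s<i<d),\qquad x_d=N^{2\kappa-2}\,\theta\cdot z.$$
These points form a lattice $\Lambda(\bfH)$ of determinant $(H_1\cdots H_s)^{-1}$.

Consider the sublattice, of rank $d-j$, on which $j$ specified coordinates among $z_1,\dots,z_s$ vanish. For its non-zero points one has $1\le|z|\ll N^2|x|$, and so (\ref{dio}) gives $N^{2-2\kappa}|x|\gg(N^2|x|)^{1-(d-j)-\eps}$. Thus
\begin{equation}\label{sep}
|x|\gg N^{(2j-s)/(d-j)-\eps}.
\end{equation}
By packing, for every $\rho>0$ this sublattice has
\begin{equation}\label{pack}
O(\rho^{d-j}N^{s-2j+\eps})
\end{equation}
non-zero points of length at most $\rho$. This allows us to extend Lemma \ref{l5} to several congruences.

\begin{lemma}\label{l6}
Place a mass $(H_1\cdots H_s)^{-1}$ at $(x(z),k_1/H_1,\dots,k_s/H_s)$ for each non-zero $z\in\Z^d$ and each $\bfk\in\N^s$ with $z_i\equiv k_i^2\pmod{2k_i}$ for $i\le s$. As $N\to\infty$, these measures converge vaguely on $\R^d\times(0,\infty)^s$ to $dx\prod_i du_i/(2u_i)$, uniformly in $\bfH$.
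\end{lemma}

\begin{proof}
By (\ref{parity}), it suffices to treat instead the conditions $c_ik_i\mid z_i$, with the $c_i$ fixed, and to obtain the limit $dx\prod du_i/(c_iu_i)$. We test against a product $f(x)\prod\varphi_i(u_i)$ of smooth functions of compact support.

For $\bfk'=(k_2,\dots,k_s)$ with $k_i\asymp H_i$, let $\Gamma_{\bfk'}$ be the sublattice of $\Lambda(\bfH)$ on which $c_ik_i\mid z_i$ for $2\le i\le s$. When $s=1$, there is just one such lattice. Its determinant is $1/H$, where
$$H=H_1\prod_{2\le i\le s}\frac{H_i}{c_ik_i}\asymp H_1.$$
Let $1/N\le\rho\le N$. A point of length at most $\rho$, at which exactly $j$ of $z_2,\dots,z_s$ vanish, lies in $O(N^{j+\eps})$ of these lattices. Hence (\ref{pack}) yields
\begin{equation}\label{avg}
\sum_{\bfk'}Z(\rho;\Gamma_{\bfk'})\ll\rho^dN^{s+\eps}\quad\text{and}\quad\sum_{\bfk'}Z_0(\rho;\Gamma_{\bfk'})\ll\rho^{d-1}N^{s-2+\eps},
\end{equation}
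where $Z_0$ counts only the points with $z_1=0$.

Call $\bfk'$ exceptional if $Z(N^{-(d+1)/d^2};\Gamma_{\bfk'})>0$ or $Z_0(N^{1/d};\Gamma_{\bfk'})>0$. By (\ref{avg}), the number of exceptional tuples is $O(N^{s-1-1/d+\eps})$, which is $o(H_2\cdots H_s)$. For every other tuple one has
$$\lambda_d(\Gamma_{\bfk'})\ll H^{-1}N^{(d^2-1)/d^2}\ll N^{-\nu},$$
and so $\Gamma_{\bfk'}$ is $\nu/2$-admissible with $\ell(x)=z_1$. We evaluate the sum over $k_1$ and $x$ by (\ref{asym}). Summation over the non-exceptional $\bfk'$ then gives the required main term.

It remains to bound the contribution of the exceptional tuples. By (\ref{avg}), the points with $z_1=0$ contribute $O(N^{s-1+\eps})$. Each other point admits $O(N^\eps)$ values of $k_1$. For fixed $R$, Lemma \ref{l1} gives
$$Z(R;\Gamma_{\bfk'})\ll N+N^{1-1/d}Z(N^{-1/d};\Gamma_{\bfk'}).$$
On summing over the exceptional tuples and using (\ref{avg}) again, we obtain a total of $O(N^{s-1/d+\eps})$. This is $o(H_1\cdots H_s)$, because $s\nu<1/d$.
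\end{proof}

\begin{proof}[The proof of Theorem \ref{t2}]
It suffices to show that the number of pairs with $X/2<\xi(\bfn)\le X$ is $|I|X/2+o(X)$. Define $N$ by $X=c_\theta N^{2\kappa}$. Put $y_i=n_i/N$ for $i\le s$ and $y_i=n_i/N^2$ for $i>s$, define $y'$ likewise from $\bfn'$, and write
$$\mathcal E(y)=\sum_{i\le s}\theta_iy_i^2+\sum_{i>s}\theta_iy_i.$$
Then $E(\bfn)=N^2\mathcal E(y)+O(1)$, and the part of the positive orthant on which $\mathcal E\le T$ has volume $c_\theta T^\kappa$.

A pair $\bfn,\bfn'\in\Z^d$ with $n_i+n_i'>0$ for $i\le s$ is determined by $n_{s+1},\dots,n_d$, together with
$$k_i=n_i+n_i',\quad z_i=n_i^2-(n_i')^2\quad(i\le s),\qquad z_i=n_i-n_i'\quad(i>s).$$
Here $\bfn\ne\bfn'$ if and only if $z\ne0$, and $x_d=N^{2\kappa-2}(E(\bfn)-E(\bfn'))$. Apply Lemma \ref{l6} with every $H_i=N$, and sum over $n_{s+1},\dots,n_d$. For $i\le s$ one has $dx_i\,du_i/(2u_i)=dy_i\,dy_i'$. Hence the points
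$$(y_1,\dots,y_d,y_1',\dots,y_{d-1}',x_d),$$
each with mass $N^{-2\kappa}$, converge vaguely to Lebesgue measure on the set where $y_i+y_i'>0$ for all $i\le s$.

Up to errors $o(1)$ in the inequalities, the pairs to be counted are those in the bounded region where all the $y_i$ and $y_i'$ are positive, and
$$\tfrac12<\mathcal E(y)^\kappa\le1,\qquad\mathcal E(y_1',\dots,y_{d-1}',0)<\mathcal E(y),\qquad c_\theta\kappa\,\mathcal E(y)^{\kappa-1}x_d\in I.$$
The second condition expresses $n_d'>0$, and the third comes from the mean value theorem. Fix $y$, and put $T=\mathcal E(y)$. Since $\theta_d=1$, the permitted $(y_1',\dots,y_{d-1}')$ have volume $\frac d{dT}(c_\theta T^\kappa)=c_\theta\kappa T^{\kappa-1}$. The permitted $x_d$ have measure $|I|/(c_\theta\kappa T^{\kappa-1})$. Thus the region has volume $c_\theta|I|/2$, which gives the desired main term.

It remains to show that few pairs have $\min k_i\le\gamma N$, when $\gamma$ is small. There are $O(N^{2t})$ choices for $n_{s+1},\dots,n_d$. It is therefore enough to prove that the number of relevant $(\bfk,z)$ is $O(\gamma N^s)+o(N^s)$. Note that $|z_i|\le k_i^2$ and $k_i\ll N$ for $i\le s$.

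Suppose first that $\min k_i\ge N^{1-\nu}$. We split into dyadic ranges $k_i\asymp H_i$, with $N^{1-\nu}\le H_i\le N$. In each range the point $x(z)\in\Lambda(\bfH)$ is bounded, so Lemma \ref{l6} gives $O(H_1\cdots H_s)$ solutions. The sum over the ranges with $\min H_i\ll\gamma N$ is $O(\gamma N^s)$.

Suppose next that some $k_i<N^{1-\nu}$, and take $\bfH=(N,\dots,N)$. By (\ref{pack}), there are $O(N^{s-j+\eps})$ solutions in which exactly $j\ge1$ of $z_1,\dots,z_s$ vanish. In the remaining solutions $z$ determines $\bfk$ in $O(N^\eps)$ ways. Moreover, $x(z)$ lies in one of $s$ bounded slabs of width $O(N^{-2\nu})$. By (\ref{sep}), distinct lattice points are $\gg N^{-s/d-\eps}$ apart, and $2\nu\le s/d$, so these slabs contain $O(N^{s-2\nu+\eps})$ points. The total is $o(N^s)$. The theorem follows on letting $N\to\infty$ and then $\gamma\to0$.
\end{proof}

\end{document}
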